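\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand\C{\mathbb C}
\newcommand\D{\mathbb D}
\newcommand\eps{\varepsilon}

\title{Entire functions tend to infinity along short paths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract.}
We determine how short an asymptotic path of an entire function can be chosen, answering a question of Erd\H os. A transcendental entire function of finite order $\rho$ tends to infinity along a path whose length in the disc of radius $r$ is at most $(\sqrt\rho+\eps)\,r\sqrt{\log r}$ for all large $r$. The constant $\sqrt\rho$ is optimal for every $\rho$. The upper bound follows from an estimate valid for functions of arbitrary growth. We also show that, in the companion problem of Erd\H os on paths in polynomial lemniscates, the extremal length lies between a positive power of the degree $n$ and $C\sqrt{n\log n}$.

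\smallskip
\noindent{\bf Keywords.} Entire function, asymptotic path, labyrinth, lemniscate.

\smallskip
\noindent{\bf Mathematics Subject Classification (2020).} 30D20, 30D15, 30C10, 31A05.

\section{Introduction and main results}

By Iversen's theorem, every transcendental entire function $f$ tends to $\infty$ along some path $\Gamma$. Let $\ell_\Gamma(r)$ be the length of the part of $\Gamma$ in $\{|z|<r\}$, and let $M(r,f)=\max_{|z|=r}|f(z)|$. Erd\H os asked for a path for which $\ell_\Gamma(r)$ grows as slowly as possible, and for an estimate of this growth in terms of $M(r,f)$; see \cite[Problem 2.41]{HL}. In particular, he asked whether $\ell_\Gamma(r)=O(r)$ can be achieved when $f$ has finite order.

If $\log M(r,f)=O(\log^2r)$, then a ray will do, by a theorem of Hayman \cite{H}. In general the linear bound fails, as Gol'dberg and Eremenko \cite{GE} and Toppila \cite{T} showed. This left the problem of finding the true rate. For functions of order $\rho$, the best upper bound known to us is that of Chang \cite{C},
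\[
 \ell_\Gamma(r)=O(r^{1+\rho/2+\eps}).
\]
Lewis, Rossi and Weitsman \cite{LRW} and Wu \cite{W} gave estimates of another kind, in terms of the values of $f$ on the path.

Long paths are also the central issue in Yang's problem on complete bounded complex submanifolds. There they are forced by a \emph{labyrinth}, a set that the submanifold avoids and that no short path can get around; see Globevnik \cite{G} and Alarc\'on \cite{A}. By measuring exactly how much growth a labyrinth costs, we find that
\begin{quote}
\emph{for entire functions of order $\rho>0$, the optimal length of an asymptotic path is $r\sqrt{\rho\log r}$.}
\end{quote}
The upper bound requires no growth assumption.

\begin{theorem}\label{th:upper}
Let $f$ be a transcendental entire function and $\eps>0$. There is a path $\Gamma$ along which $f\to\infty$ and such that, for all large $r$,
\[
 \ell_\Gamma(r)\le(1+\eps)\,r\sqrt{\log\log M((1+\eps)r,f)} .
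\]
\end{theorem}

\begin{theorem}\label{th:lower}
For every $0<\rho<\infty$ there is an entire function $f$ of order $\rho$ such that every path $\Gamma$ along which $f\to\infty$ satisfies
\[
 \limsup_{r\to\infty}\frac{\ell_\Gamma(r)}{r\sqrt{\log r}}\ge\sqrt\rho .
\]
\end{theorem}

Together they settle the problem for every finite order.

\begin{corollary}
For $0\le\rho<\infty$,
\[
 \max_f\ \inf_\Gamma\ \limsup_{r\to\infty}
 \frac{\ell_\Gamma(r)}{r\sqrt{\log r}}=\sqrt\rho ,
\]
where $f$ ranges over the transcendental entire functions of order $\rho$, and $\Gamma$ over the paths along which $f\to\infty$.
\end{corollary}

The variant of the problem for finite asymptotic values is not treated here.

Erd\H os posed a similar question for polynomials \cite[Problem 4.22]{HL}. If $f$ is monic of degree $n$ and has all its zeros in the closed unit disc, then, as Clunie and Netanyahu observed, the set $\{|f|\le1\}$ contains a path from $0$ to the unit circle. Let $S(n)$ be the supremum over such $f$ of the shortest length of such a path. Erd\H os expected $S(n)$ to tend to infinity, though not too fast. Pendyala \cite{Pe} obtained $c\sqrt{\log n}\le S(n)\le\pi n$. In Section \ref{sec:lem} we improve both bounds.

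\begin{theorem}\label{th:lem}
There are $\beta,C>0$ such that $n^\beta\le S(n)\le C\sqrt{n\log n}$ for all large $n$.
\end{theorem}

Thus $S(n)$ has power growth. We do not determine the exponent.

\medskip
\noindent{\bf Method of proof.}
For Theorem \ref{th:lower} we use a scheme resembling that of \cite{A}, in which the labyrinths and the function are produced in one induction and each labyrinth is adapted to the function already built. In one variable, the closest precedent is the construction in \cite{GE}, a product of polynomials that are small on spirals. What we add is the exact cost: a labyrinth of length $\ell$ in the disc of radius $r$ can be imposed by a polynomial of degree about $\exp(\ell^2/r^2)$. Faber polynomials replace the qualitative approximation theorem; they were also applied to a maze in \cite{Pe}.

Theorem \ref{th:upper} says that no cheaper labyrinth exists. As in \cite{LRW}, we follow a chain of points at which $\log|f|$ grows geometrically. The new feature is that the steps are taken in balls of the \emph{intrinsic} metric of a tract. The key estimate, Lemma \ref{lem:area}, shows that a long step uses up a large area. It adapts the classical differential inequalities of Ahlfors and Carleman to the level curves of the intrinsic distance. It applies to tracts of any connectivity and has the same constant as a straight strip.

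\section{Preliminaries}

Paths are locally rectifiable. We write $\D$ for the open unit disc and $|E|$ for the area of a set $E$. The letters $c,C$ denote positive constants that may change from line to line and depend only on their subscripts.

\subsection{Faber polynomials}\label{ss:faber}
Let $W\subset\C$ be a continuum with more than one point and connected complement. Let $\varphi$ map this complement conformally onto $\{|w|>1\}$, with $\varphi(\infty)=\infty$. The Green function is $G=G_W=\log|\varphi|$, extended by $0$ on $W$. The capacity of $W$ is at least $\frac14\operatorname{diam}W$. Writing $G$ as an equilibrium potential, we therefore get
\begin{equation}\label{eq:G}
 G(z)\le\log\frac{4(|z|+r)}{\operatorname{diam}W}
 \qquad\text{if }W\subset r\overline\D .
\end{equation}
The Faber polynomial $F_m$ is the polynomial part of $\varphi^m$ at $\infty$. The Grunsky inequalities \cite[Chapter 3]{Po} give
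\[
 F_m=\varphi^m+m\sum_{k\ge1}b_{mk}\varphi^{-k},
 \qquad \sum_{k\ge1}k|b_{mk}|^2\le\frac1m \qquad(m\ge1).
\]
By the Cauchy--Schwarz inequality, $|F_m-\varphi^m|^2\le-m\log(1-e^{-2G})$. Together with the maximum principle, this yields
\begin{equation}\label{eq:F}
 |F_m-\varphi^m|\le m\ \text{ on }\{G\ge1/m\},
 \qquad |F_m|\le4m\,e^{mG}\ \text{ on }\C .
\end{equation}
If $H$ is holomorphic near $\{G\le\tau\}$ and $|H|\le B$ on this set, then $H$ has a Faber expansion $H=\sum_{m\ge0}a_mF_m$ on $W$, with $|a_m|\le Be^{-m\tau}$.

\subsection{Labyrinths}

\begin{definition}
Let $2\le J<K$ be integers. For even $j$ put
$\sigma_j=\{je^{it}:0\le t\le2\pi-1/j\}$, and for odd $j$ put
$\sigma_j=\{je^{-it}:0\le t\le2\pi-1/j\}$.
The \emph{circular labyrinth} is
\[
 W_{J,K}=[J,K]\cup\sigma_J\cup\dots\cup\sigma_K .
\]
The arc $\{|z|=j\}\setminus\sigma_j$ is the $j$-th \emph{gate}. The slit annulus $\{j<|z|<j+1,\ 0<\arg z<2\pi\}$ is the $j$-th \emph{corridor}.
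\end{definition}

The set $W_{J,K}$ is a continuum with connected complement. Its gates have length $1$ and lie alternately below and above the segment $[J,K]$.

\begin{lemma}\label{lem:lab}
Let $0<\delta\le1/4$ and $J=\lceil\delta K\rceil$. For all large $K$, the labyrinth $W=W_{J,K}$ has the following properties.
\begin{itemize}
\item[(i)] A path from $\{|z|<J\}$ to $\{|z|>K\}$ that avoids $W$ has length at least $(1-2\delta^2)\pi K^2$ inside $K\D$.
\item[(ii)] $G_W(0)\ge\exp(-(1+\delta)\pi^2K^2)$.
\end{itemize}
\end{lemma}

\begin{proof}
For $J\le j<K$, the path in (i) has a subpath in the $j$-th corridor joining its two gates. The argument varies along it by at least $2\pi-2/j$, so its length is at least $2\pi j-2$. Summing over $j$ gives (i).

For (ii), Harnack's inequality says that $|\nabla\log G|$ is at most the density of the hyperbolic metric, of curvature $-1$, of any simply connected subdomain of $\C\setminus W$. In particular it is at most $2/\operatorname{dist}(\cdot,W)$. Join $0$ to the circle $|z|=2K$ by a curve that crosses each gate radially at its midpoint and follows the circle $|z|=\sqrt{j(j+1)}$ in the $j$-th corridor. This curve stays at distance at least $c$ from $W$. Hence its radial pieces contribute at most $CK$ to the variation of $\log G$.

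The logarithm maps the $j$-th corridor onto a rectangle of length $2\pi$ and width $h$, where $1/(j+1)\le h\le1/j$. It maps the circular piece into the midline. On the midline of an infinite strip of width $h$, the hyperbolic density is $\pi/h$. Since long rectangles exhaust the strip, the density on the midline of our rectangle is at most $(1+\delta/2)\pi/h$, except within distance $C_\delta h$ of the short sides. The exceptional parts of the curve have Euclidean length at most $C_\delta$. So the $j$-th corridor contributes at most $(1+\delta/2)2\pi^2(j+1)+C_\delta$.

The total variation of $\log G$ is thus at most $(1+\delta/2)\pi^2K^2+C_\delta K$. Since $G\ge\log2$ on $|z|=2K$, (ii) follows.
\end{proof}

\subsection{Intrinsic balls}\label{ss:balls}
Let $F$ be a nonconstant meromorphic function on $\C$, let $D$ be a component of $\{|F|>1\}$, and put $v=\log|F|$ on $D$. Let $d(z,\zeta)$ be the infimum of the lengths of paths in $D$ from $z$ to $\zeta$, and set
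\[
 B(z,s)=\{\zeta\in D:d(z,\zeta)\le s\}.
\]
The function $d(z,\cdot)$ is locally $1$-Lipschitz. Since $v\to0$ at the finite boundary points of $D$, the set $B(z,s)\cap\{v\ge a\}$ is compact for each $a>0$.

If $F$ is entire, it follows that $v$ attains its maximum on $B(z,s)$. By the maximum principle, it does so only at points at distance exactly $s$ from $z$. This maximum is a continuous and strictly increasing function of $s$.

\section{Proof of Theorem \ref{th:upper}}

We prove the following statement, in which the tract and the initial point may be prescribed.

\begin{theorem}\label{th:tract}
Let $F$ be a nonconstant entire function, $D$ a component of $\{|F|>1\}$, $z_0\in D$, and $\eps>0$. There is a path $\Gamma$ in $D$ from $z_0$ to $\infty$ such that, for all large $r$,
\[
 \ell_\Gamma(r)\le(1+\eps)\,r\sqrt{\log\log M((1+\eps)r,F)} .
\]
\end{theorem}

The heart of the matter is the next lemma. We allow poles in it for the sake of Section \ref{sec:lem}.

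\begin{lemma}\label{lem:area}
In the setting of Subsection \ref{ss:balls}, let $U$ be a convex domain containing no pole of $F$. Assume that $B(z,s)\subset U$ and that $v\le e^Lv(z)$ on $B(z,s)$, where $L\ge0$. Put
\[
 A=\big|\{\zeta\in B(z,s):v(\zeta)>v(z)/2\}\big| .
\]
Then, for every $\eps>0$,
\begin{equation}\label{eq:area}
 s\le\Big((1+\eps)\sqrt{L/\pi}+C_\eps\Big)\sqrt A .
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $\eps<1/2$ and $A\le s^2$. Multiplying $v$ by a constant, we also assume that $v(z)=2$. Choose a regular value $a\in[1,3/2]$ of $v$. Put $w=(v-a)^+$ on $D\cap U$ and $w=0$ on $U\setminus D$. Then $w$ is continuous and subharmonic on $U$, and harmonic where it is positive. Moreover, $w(z)\ge1/2$, and $w\le2e^L$ on $B(z,s)$.

Fix $0<\eta<\eps s/2$. Mollifying $d(z,\cdot)$ gives a smooth function $\varrho$ near the compact set $X=B(z,s)\cap\{v\ge a\}$ such that
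\[
 |\nabla\varrho|\le1,\qquad|\varrho-d(z,\cdot)|<\eta .
\]
Let $T$ be the set of $t\in(\eta,(1-\eps)s)$ that are regular values both of $\varrho$ on $X$ and of its restriction to the level curves $\{v=a\}$ in $X$. By Sard's theorem, $T$ is an open set of full measure in this interval.

For $t\in T$, let $\Omega_t$ be the component of $X\cap\{v>a\}\cap\{\varrho<t\}$ containing $z$. These domains increase with $t$ and lie in $B(z,(1-\eps/2)s)$. Each is bounded by finitely many disjoint, piecewise smooth Jordan curves. Denote the outer one by $C_t$. Set
\[
 \Sigma_t=\partial\Omega_t\cap\{w>0\},\qquad
 \theta(t)=\operatorname{length}\Sigma_t,\qquad
 E(t)=\int_{\Omega_t}|\nabla w|^2 .
\]
Since $\varrho=t$ on $\Sigma_t$ and $|\nabla\varrho|\le1$, the coarea formula gives
\begin{equation}\label{eq:coarea}
 \int_T\theta\,dt\le A,\qquad
 E'(t)\ge\int_{\Sigma_t}|\nabla w|^2\quad(t\in T).
\end{equation}
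Let $T_0$ be the set of $t\in T$ such that $w>0$ on all of $C_t$, and let $T_1=T\setminus T_0$.

\begin{claim}\label{cl:1}
The measure of $T_0$ is at most $\sqrt A$.
\end{claim}

Let $\mu(t)$ be the measure of $T_0\cap(0,t)$. Fix $t\in T_0$ and a shortest segment from $z$ to $C_t$. For every $t'<t$ in $T_0$, the curve $C_{t'}$ surrounds $z$ and lies inside $C_t$, so it meets the segment. Thus $\varrho$ takes the value $t'$ on the part of the segment in $X$. As $\varrho$ is locally $1$-Lipschitz, the segment has length at least $\mu(t)$. Since $C_t$ surrounds $z$, it follows that $\theta(t)\ge2\mu(t)$. Hence $A\ge\int_{T_0}2\mu(t)\,dt$, which is the square of the measure of $T_0$. This proves Claim \ref{cl:1}.

\begin{claim}\label{cl:2}
For $t\in T_1$ we have $E'(t)\ge\max\{2\pi E(t),1\}/\theta(t)$.
\end{claim}

By Green's formula, $E(t)=\int_{\Sigma_t}w\,\partial_\nu w$, where $\nu$ is the outer normal of $\Omega_t$. Because $t\in T_1$, every closed curve in $\Sigma_t$ is an inner boundary curve of $\Omega_t$. Such a curve bounds a Jordan domain in $U$, into which $\nu$ points and on which $w^2$ is subharmonic. Its contribution to the integral is therefore nonpositive.

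The rest of $\Sigma_t$ consists of arcs $\alpha$, of length at most $\theta(t)$, with $w=0$ at both ends. Let $\partial_\tau$ be the tangential derivative. Wirtinger's inequality gives
\[
 \int_\alpha w\,\partial_\nu w
 \le\frac{\theta(t)}\pi\,
 \|\partial_\tau w\|_{L^2(\alpha)}\|\partial_\nu w\|_{L^2(\alpha)}
 \le\frac{\theta(t)}{2\pi}\int_\alpha|\nabla w|^2 .
\]
Summing over the arcs and using \eqref{eq:coarea}, we get $E'\ge2\pi E/\theta$.

By the maximum principle, $w\ge1/2$ at some point of $C_t$. On the arc $\alpha$ through that point, $\int_\alpha|\partial_\tau w|\ge1$. The Cauchy--Schwarz inequality then gives $E'\ge1/\theta$. This proves Claim \ref{cl:2}.

\smallskip
Next we bound $E$ from above. Take a cutoff function $\chi$ of $d(z,\cdot)$ that equals $1$ on $B(z,(1-\eps/2)s)$, vanishes off $B(z,s)$, and satisfies $|\nabla\chi|\le2/(\eps s)$. Caccioppoli's inequality gives
\[
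 E(t)\le\int\chi^2|\nabla w|^2\le4\int w^2|\nabla\chi|^2
 \le\frac{64\,e^{2L}A}{\eps^2s^2}\le\frac{64\,e^{2L}}{\eps^2}.
\]
Since $E$ is nondecreasing, Claim \ref{cl:2} now yields
\[
 \int_{T_1}\frac{dt}{\theta(t)}
 \le\int_0^{64e^{2L}/\eps^2}\frac{dx}{\max\{2\pi x,1\}}
 \le\frac L\pi+C_\eps .
\]
By Claim \ref{cl:1}, the Cauchy--Schwarz inequality and \eqref{eq:coarea},
\[
 (1-\eps)s-\eta-\sqrt A\le\int_{T_1}dt\le\sqrt A\,\sqrt{L/\pi+C_\eps}.
\]
Letting $\eta\to0$ and renaming $\eps$, we obtain \eqref{eq:area}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:tract}]
Assume that $\eps<1$ and put $\kappa=\eps/8$. Fix $L\ge1$, to be chosen in terms of $\eps$. Define levels
\[
 t_0=v(z_0),\qquad t_{2j+1}=e^Lt_{2j},\qquad t_{2j+2}=2t_{2j+1}.
\]

\smallskip\noindent\emph{Step 1: the path.}
Given $z_i\in D$ with $t_p\le v(z_i)<t_{p+1}$, let $s_i$ be the largest $s\le\kappa(1+|z_i|)$ such that $v\le t_{p+1}$ on $B(z_i,s)$. Let $z_{i+1}$ be a maximum point of $v$ on $B_i=B(z_i,s_i)$. Call step $i$ \emph{complete of rank $p$} if $v(z_{i+1})=t_{p+1}$. Otherwise call it \emph{incomplete}; in this case $s_i=\kappa(1+|z_i|)$. There is at most one complete step of each rank.

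The values $v(z_i)$ increase strictly, so $z_j\notin B_i$ for $j>i+1$. Since also $d(z_i,z_{i+1})=s_i$, we have
\begin{equation}\label{eq:sep}
 d(z_i,z_j)\ge s_i\qquad\text{for all }j>i .
\end{equation}
We claim that $z_i\to\infty$. Otherwise a subsequence converges, and its limit lies in $D$ because $v(z_i)\ge t_0$. Then $v(z_i)$ is bounded, so all but finitely many steps are incomplete and have $s_i\ge\kappa$. This contradicts \eqref{eq:sep}.

Join $z_i$ to $z_{i+1}$ by a path $\gamma_i$ in $D$ of length at most $(1+\eps)s_i$. Their concatenation $\Gamma$ tends to $\infty$.

Let $I(r)$ be the set of $i$ such that $\gamma_i$ meets $r\D$, and put $R=(1+\eps)r$. For $i\in I(r)$ we have $1+|z_i|<(1+r)/(1-2\kappa)$. Since $(1+\kappa)/(1-2\kappa)\le1+\eps/2$, it follows that $B_i\subset R\D$ for all $i\in I(r)$ when $r$ is large.

\smallskip\noindent\emph{Step 2: incomplete steps.}
Consider the incomplete steps with $2^k\le1+|z_i|<2^{k+1}$. By \eqref{eq:sep}, the balls $B(z_i,\kappa2^k/3)$ are pairwise disjoint. They lie in $2^{k+2}\D$, and by Lemma \ref{lem:area} each has area at least $c_{\eps,L}4^k$. So there are at most $C_{\eps,L}$ of them. Summing over $k$, the incomplete steps in $I(r)$ satisfy
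\[
 \sum s_i\le C_{\eps,L}\,r .
\]

\smallskip\noindent\emph{Step 3: complete steps.}
Put $b=\log M(R,F)$. If $i\in I(r)$ is complete of rank $2j$ or $2j+1$, then $e^{(j+1)L}t_0\le v(z_{i+1})\le b$. Hence, for each parity of the rank, there are at most $N=L^{-1}\log(b/t_0)$ such steps.

Apply Lemma \ref{lem:area} to $B_i$, with the exponent $L$ if the rank $p$ is even and $\log2$ if it is odd. The set whose area $A_i$ appears in the lemma lies in
\[
 R\D\cap D\cap\{t_p/2<v\le t_{p+1}\}.
\]
For ranks of the same parity these sets are pairwise disjoint. Thus $\sum\sqrt{A_i}\le\sqrt{N\pi R^2}$ for each parity, and the complete steps in $I(r)$ satisfy
\[
 \sum s_i\le\Big((1+\eps)\sqrt{L/\pi}+C_\eps\Big)\sqrt{N\pi R^2}
 =\Big(1+\eps+C_\eps\sqrt{\pi/L}\Big)R\sqrt{\log(b/t_0)} .
\]

Choose $L$ so that $C_\eps\sqrt{\pi/L}\le\eps$. As $b\to\infty$ with $r$, Steps 2 and 3 give
\[
 \ell_\Gamma(r)\le(1+\eps)^2(1+3\eps)\,r\sqrt{\log b}
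\]
for large $r$. Since $\eps$ is arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:upper}]
Apply Theorem \ref{th:tract} to $F(z)=(f(z)-f(0))/z$. On the resulting path $|f(z)|\ge|z|-|f(0)|$, so $f\to\infty$ along it. Moreover, $M(r,F)\le M(r,f)$ for $r\ge2$.
\end{proof}

\section{Proof of Theorem \ref{th:lower}}

The inductive step is provided by the following lemma. The exponent $q$ will be dictated by the factors chosen earlier.

\begin{lemma}\label{lem:step}
Let $\rho>0$, $0<\delta\le1/4$ and $q>0$. For every sufficiently large $r$ there are a compact set $\Lambda\subset\{\delta r\le|z|\le r\}$ and a polynomial $P$ with the following properties.
\begin{itemize}
\item[(a)] A path from $\delta r\D$ to $\{|z|>r\}$ that avoids $\Lambda$ has length at least $(1-3\delta)\,r\sqrt{\rho\log r}$ inside $r\D$.
\item[(b)] $|P|\le r^{-q}$ on $\Lambda$.
\item[(c)] $P(0)=1$, and $|P(z)-1|\le\delta$ for $|z|\le1/\delta$.
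\item[(d)] $\log|P(z)|\le\delta|z|^\rho$ for $|z|\ge1$.
\end{itemize}
\end{lemma}

\begin{proof}
All estimates below hold for large $r$. Put
\[
 K=\Big\lfloor\tfrac1\pi\sqrt{(1-2\delta)\rho\log r}\Big\rfloor,\qquad
 J=\lceil\delta K\rceil,\qquad\Lambda=\frac rK\,W_{J,K}.
\]
Lemma \ref{lem:lab}(i) gives (a). Let $\varphi$, $G$ and $F_m$ be associated with $\Lambda$ as in Subsection \ref{ss:faber}. By Lemma \ref{lem:lab}(ii) and \eqref{eq:G},
\[
 G(0)\ge r^{-(1-\delta)\rho},\qquad G(z)\le\log\big(4(1+|z|/r)\big).
\]
Let $m=\lceil\log^2r/G(0)\rceil$. Then
\begin{equation}\label{eq:m}
 m\le r^{(1-\delta/2)\rho},\qquad\log^2r\le mG(0)\le2\log^2r .
\end{equation}

On the disc $|z|\le\delta r/2$, Harnack's inequality gives $G(0)/3\le G\le3G(0)$. By \eqref{eq:F} and \eqref{eq:m}, $|F_m/\varphi^m-1|\le1/2$ on this disc. Define
\[
 P=F_m/F_m(0).
\]
On $\Lambda$ we have $|P|\le8m\,e^{-\log^2r}$, which proves (b).

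On $|z|\le\delta r/2$, the polynomial $P$ has no zeros and $\log|P|\le5\log^2r$. The Borel--Carath\'eodory inequality gives
\[
 |\log P(z)|\le\frac{40\log^2r}{\delta}\,\frac{|z|}r
 \qquad\text{for }|z|\le\delta r/4 .
\]
This proves (c). It also proves (d) for $1\le|z|\le\delta r/4$, because there $|z|/r\le|z|^\rho r^{-\min\{\rho,1\}}$. For $|z|\ge\delta r/4$ we use \eqref{eq:F}, \eqref{eq:m} and $|F_m(0)|\ge1$:
\[
 \log|P(z)|\le\log4m+m\log\big(4(1+|z|/r)\big)
 \le C_{\rho,\delta}\,m\,(|z|/r)^\rho\le\delta|z|^\rho .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:lower}]
Start with $f_0=1$ and $r_0=3$. Given a polynomial $f_{k-1}$ and a radius $r_{k-1}$, set
\[
 \delta_k=\min\{4^{-k},1/r_{k-1}\},\qquad q_k=\deg f_{k-1}+2 .
\]
Choose $r_k>k/\delta_k$ so large that Lemma \ref{lem:step} applies to $\rho,\delta_k,q_k$, and that $|f_{k-1}|\le r_k^{q_k-1}$ on $r_k\overline\D$. Let $\Lambda_k$ and $P_k$ be given by the lemma, and put $f_k=f_{k-1}P_k$.

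By (c), the sequence $f_k$ converges locally uniformly to an entire function $f$ with $f(0)=1$. By (d), $\log M(r,f)\le r^\rho$ for $r\ge1$. By (b) and (c),
\[
 |f|\le\frac1{r_k}\prod_{j>k}(1+\delta_j)<\frac2{r_k}\qquad\text{on }\Lambda_k .
\]
The sets $\Lambda_k$ tend to $\infty$, so $f$ is transcendental.

A path $\Gamma$ along which $f\to\infty$ starts in $\delta_kr_k\D$ and avoids $\Lambda_k$ for all large $k$. By (a),
\[
 \ell_\Gamma(r_k)\ge(1-3\delta_k)\,r_k\sqrt{\rho\log r_k}.
\]
This is the required lower bound. Finally, $f$ has order at most $\rho$, and Theorem \ref{th:upper} excludes a smaller order.
\end{proof}

\section{Shortest paths in lemniscates have power growth}\label{sec:lem}

The upper bound in Theorem \ref{th:lem} is another consequence of Lemma \ref{lem:area}. For the lower bound, circular labyrinths are too costly, because their inner walls are exponentially hard to reach from infinity. We use instead a single corridor along a fractal curve, whose walls are easily reached from outside. The curve comes from a standard lacunary example in the theory of integral means; see \cite[Chapter 8]{Po2}.

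We need three classical results.
\begin{itemize}
\item \emph{Remez's inequality} \cite{BG}. If $p$ is a real polynomial of degree at most $k$ on $\mathbb R^2$ and $E\subset\D$ has positive area, then $\sup_\D|p|\le(C/|E|)^k\sup_E|p|$.
\item \emph{The Becker--Pommerenke criterion} \cite{BP}. If $\psi$ is holomorphic on the upper half-plane, $\psi'\ne0$, and $2\operatorname{Im}\zeta\,|\psi''(\zeta)/\psi'(\zeta)|\le1/2$, then $\psi$ extends to a $3$-quasiconformal homeomorphism of $\C$.
\item \emph{Mori's theorem} \cite{Ah}. A $3$-quasiconformal homeomorphism $g$ of $\D$ with $g(0)=0$ satisfies $|g(z)-g(z')|\le16|z-z'|^{1/3}$.
\end{itemize}

\begin{proof}[Proof of the upper bound in Theorem \ref{th:lem}]
Let $f(z)=\prod_{j=1}^n(z-a_j)$ with $|a_j|\le1$, and put $f^*(z)=\prod(1-\bar a_jz)$. Then $|f|\le|f^*|$ on $\overline\D$ and $f^*(0)=1$. It suffices to find a short path in $\overline\D\cap\{|f^*|\le1\}$, and we may assume that $f^*$ is nonconstant.

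Choose $z_0\in\D\setminus\{0\}$ with $|f^*|<1$ on the segment $(0,z_0]$. We use the notation of Subsection \ref{ss:balls} for $F=1/f^*$ and the component $D$ containing $z_0$. Along the outward radial segment from a point $z$ to the unit circle, each factor of $f^*$ at most doubles in modulus. So this segment completes the path whenever $v(z)\ge n$.

Given $z_i\in D\cap\D$ with $v_i=v(z_i)<n$, let $s_i$ be the supremum of those $s$ for which $B(z_i,s)\subset\D$ and $v\le2v_i$ on $B(z_i,s)$. By Lemma \ref{lem:area},
\[
 s_i^2\le C|E_i|,\qquad\text{where }E_i=D\cap\D\cap\{v_i/2<v\le2v_i\}.
\]
By the definition of $s_i$, some path in $D$ of length at most $3s_i$ leads from $z_i$ to the unit circle or to a point where $v=2v_i$. Let $z_{i+1}$ be the first such point on it. Stop if $|z_{i+1}|=1$ or $v(z_{i+1})\ge n$. The process is finite. No point lies in more than two of the sets $E_i$, so $\sum s_i^2\le C$.

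The real polynomial $p=1-|f^*|^2$ has degree at most $2n$, and $0\le p\le4v_i$ on $E_i$. If a later step starts at $z_j$, then $v_j<n$, and hence $p(z_j)=1-e^{-2v_j}\ge v_j/(2n)$. Remez's inequality gives
\[
 2^{j-i}=v_j/v_i\le8n\,(C/s_i^2)^{2n}.
\]
Therefore, for $0<\sigma\le1$, at most $Cn\log(2/\sigma)$ steps have $s_i\ge\sigma$. By the Cauchy--Schwarz inequality, the steps with $s_i\ge1/n$ have total length at most $C\sqrt{n\log n}$. The others have total length at most $C\sum_{2^k\ge n}nk2^{-k}\le C\log n$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{th:lem}]
\emph{Step 1: the corridor.}
Define $\psi$ on the upper half-plane by
\[
 \psi'(\zeta)=\exp\Big(a\sum_{k\ge0}e^{2\pi i2^k\zeta}\Big).
\]
The sum $\sum_k2^kye^{-2\pi2^ky}$ is bounded for $y>0$, so we can fix $a>0$ for which the Becker--Pommerenke criterion applies. We denote the extension by $\psi$ as well.

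In the expansion of $\sqrt{\psi'}$, the coefficient of $e^{2\pi ij\zeta}$ is at least $(a/2)^{e(j)}$, where $e(j)$ is the sum of the binary digits of $j$. For $y=2^{-k}$, Parseval's formula gives
\begin{equation}\label{eq:mean}
 \int_0^1|\psi'(x+iy)|\,dx\ge e^{-4\pi}(1+a^2/4)^k=e^{-4\pi}y^{-\gamma},
\end{equation}
where $\gamma=\log_2(1+a^2/4)>0$. From now on $k$ is large. Put
\[
 R=\{-y\le\operatorname{Re}\zeta\le1,\ y/2\le\operatorname{Im}\zeta\le3y/2\},
 \qquad\Psi=\lambda(\psi-\psi(iy)),\qquad W=\Psi(R).
\]
Here $\lambda>0$ is independent of $y$ and so small that $W\subset\frac12\overline\D$. The origin is an interior point of $W$, and $\operatorname{diam}W\ge c$. Let $\Lambda$ be the image under $\Psi$ of the left, top and bottom sides of $R$.

A path from $0$ to the unit circle that avoids $\Lambda$ first leaves $W$ through the image of the right side of $R$. The bound on $\psi''/\psi'$ gives $|\psi'(x+it)|\ge c|\psi'(x+iy)|$ for $y/2\le t\le3y/2$. By \eqref{eq:mean}, such a path has length at least $cy^{-\gamma}$.

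\smallskip\noindent\emph{Step 2: a polynomial with positive real part on $\Lambda$.}
Let $V$ be the open $y/4$-neighborhood of $R$. Define a holomorphic function $H$ on $\Psi(V)$ by
\[
 H(\Psi(\zeta))=1-e^{2\pi(\zeta-iy)/y}.
\]
Then $H(0)=0$, $\operatorname{Re}H\ge1/2$ on $\Lambda$, and $|H|\le e^{C/y}$.

For each $\zeta\notin V$, the convex set $R$ lies in a disc of radius at most $C/y$ whose distance from $\zeta$ is at least $y/8$. Comparison with the Green function of this disc gives $G_R(\zeta)\ge cy^2$. Let $\varphi_R$ and $\varphi_W$ be the exterior conformal maps of $R$ and $W$. Mori's theorem, applied to $\varphi_R\circ\Psi^{-1}\circ\varphi_W^{-1}$ in the coordinate $1/w$, shows that $G_W\ge cy^6$ off $\Psi(V)$.

Consequently the Faber coefficients of $H$ on $W$ satisfy $|a_m|\le\exp(C/y-cmy^6)$. By \eqref{eq:F}, the partial sum of degree $N=y^{-8}$ differs from $H$ by less than $1/8$ on $W$. Subtracting its value at $0$, we get a polynomial $Q$ with
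\[
 \deg Q\le N,\qquad Q(0)=0,\qquad\operatorname{Re}Q\ge1/4\ \text{ on }\Lambda .
\]
By \eqref{eq:G} and \eqref{eq:F}, $|Q|\le C_1^N$ on $\overline\D$ for an absolute constant $C_1>1$.

\smallskip\noindent\emph{Step 3: the monic polynomial.}
Put $g=1+Q/(2C_1^N)$, which has no zeros in $\overline\D$. For $n>N$ set
\[
 f(z)=g(z)+z^n\,\overline{g(1/\bar z)}=g(z)\,(1+B(z)).
\]
Since $g(0)=1$, the polynomial $f$ is monic of degree $n$. The function $B$ is holomorphic near $\overline\D$, has modulus $1$ on the unit circle, and vanishes at $0$ to order at least $n-N$. Thus $|B(z)|\le|z|^{n-N}$ on $\D$, and $f$ has no zeros in $\D$. As $f(z)=z^n\overline{f(1/\bar z)}$, all zeros of $f$ lie on the unit circle. On $\Lambda$,
\[
 |f|\ge\Big(1+\frac1{8C_1^N}\Big)\big(1-2^{N-n}\big)>1,
\]
provided that $n\ge C_2N$ for a suitable absolute constant $C_2>1$.

Given a large $n$, take the largest $k$ with $C_22^{8k}\le n$. Every path in $\{|f|\le1\}$ avoids $\Lambda$, so Step 1 gives $S(n)\ge c\,n^{\gamma/8}$. Hence the lower bound holds with any $0<\beta<\gamma/8$.
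\end{proof}

\end{document}
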